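\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[height=22.5cm, width=16cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thm}{Theorem}

\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\numberwithin{equation}{section}

\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\lie}[1]{{\mathfrak{#1}}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sp}{Sp}

\title{Automorphic eigenfunctions of exponential growth on bounded symmetric
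domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Miatello and Wallach conjectured that in real rank at least two the condition of
moderate growth can be omitted from the definition of an automorphic form. We
construct counterexamples for every simple group of Hermitian type and rank at
least two, in particular for all Siegel modular groups of degree at least two.
We also show that the automorphic cohomology of the period domain with Hodge
numbers $(1,1,1,1)$ is infinite-dimensional.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semi-simple linear Lie group with maximal compact
subgroup $K$ and let $\Gamma\subset G$ be an irreducible lattice. An automorphic
form is a smooth function $f$ on $\Gamma\backslash G$ which is finite under $K$
and under the center of the enveloping algebra $U(\lie{g}^\C)$, and which has
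moderate growth, i.\,e.\ satisfies $\abs{f(g)}\leq C\norm{g}^N$ for some $C$ and
$N$. It is natural to ask when the last condition follows from the others.

In rank one it does not follow in general. The modular function $j$ is a
counterexample, and so are the Poincar\'e series formed with growing Whittaker
functions in~\cite{Nie} and~\cite{MW}. In higher rank, holomorphic automorphic
forms have moderate growth by Koecher's principle (\cite{Koe}, \cite{BB}), and
for many groups even the convergence of their Fourier expansions is automatic
(see~\cite{Pol}). In 1989 Miatello and Wallach conjectured that the growth
condition is redundant whenever $G$ has real rank at least two, and they verified
this for certain lattices in products of rank one groups (\cite{MW}). Miller and
Trinh confirmed it for eigenfunctions on
${\rm{SL}}(3,\Z)\backslash{\rm{SL}}(3,\R)/{\rm{SO}}(3)$ under additional
hypotheses, such as absolute convergence of the Fourier expansion (\cite{MT}).
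We will show that the conjecture is false.

Suppose that $D=G/K$ is an irreducible bounded symmetric domain. By a
transvection we mean a non-trivial element of a long root subgroup of $G$ (see
Definition~\ref{Def:Transvection}).

\begin{thm}
Let $G$ be simple of Hermitian type and of real rank at least two, and let
$\Gamma\subset G$ be a lattice containing a transvection. Then there exist a
character $\chi$ of $K$, a character $\lambda$ of $U(\lie{g}^\C)^K$ and an
infinite-dimensional space of smooth functions $f$ on $G$ with
\begin{equation*}
f(\gamma g\kappa)=\chi(\kappa)f(g)\quad\text{and}\quad Lf=\lambda(L)f\qquad
\bigl(\gamma\in\Gamma,\ \kappa\in K,\ L\in U(\lie{g}^\C)^K\bigr)
\end{equation*}
such that no non-zero element of this space has moderate growth.
\end{thm}

The algebra $U(\lie{g}^\C)^K$ contains the center of $U(\lie{g}^\C)$, so these
functions satisfy all other conditions for automorphic forms. Every group $G$ as
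in the theorem contains a lattice with a transvection. Examples are the
subgroups of finite index in $\Sp(2n,\Z)$, $n\geq2$, and all non-uniform lattices
in ${\rm{SO}}(2,n)^0$ for odd $n\geq5$. The character $\chi$ in our examples is
non-trivial. We do not decide whether the conjecture holds for right
$K$--invariant functions, or for groups which are not of Hermitian type.

The construction also applies to a problem from Hodge theory. On a non-classical
period domain $\Omega$ the role of holomorphic automorphic forms is played by the
$\Gamma$--invariant classes in the only non-vanishing cohomology group of a
sufficiently negative homogeneous line bundle. This automorphic cohomology was
introduced by Griffiths (see~\cite{Gri}), and the question whether it is
finite-dimensional for arithmetic $\Gamma$ goes back to Wells and Wolf
(\cite{WW}). For square-integrable classes the answer is positive (\cite{Wil}).
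Without a growth condition it is negative, even in higher rank.

\begin{thm}
Let $\Omega$ be the period domain of polarized Hodge structures of weight three
with Hodge numbers $(1,1,1,1)$, and let $\Gamma$ have finite index in
$\Sp(4,\Z)$. Then $H^1(\Omega,\mathcal{L})^\Gamma$ is infinite-dimensional for
every sufficiently negative homogeneous line bundle $\mathcal{L}$ on which
$-1\in\Sp(4,\R)$ acts trivially.
\end{thm}

Our construction resembles the argument by which Miebach proved in~\cite{Mie} that cyclic
quotients of bounded homogeneous domains are Stein. He uses an equivariant
holomorphic submersion $\pi\colon D\to D'$ whose fibers are unit balls, which
goes back to~\cite{Pya}, in order to divide a problem of higher rank into a rank
one problem on the fibers and a problem on the base. We take a Fourier-Jacobi
coefficient of a holomorphic cusp form with respect to $\pi$ and multiply it by a
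function $u(y)$ of the height $y$ in the fibers. Since $\pi$ is holomorphic,
\emph{every} invariant differential operator acts on this product through an
ordinary differential operator in $u$. The whole system of eigenvalue equations
therefore reduces to a single Kummer equation, as it does on the ball. We choose
the solution which is small for $y\to0$ and grows exponentially for $y\to\infty$.
The resulting eigenfunction is bounded on every level set of $y$, and for this
reason its Poincar\'e series converges.

The use of Poincar\'e series of growing solutions is taken from~\cite{Nie}
and~\cite{MW}. For $\Sp(4,\R)$ the differential equations of Fourier-Jacobi
coefficients of discrete series have been studied by Hirano (\cite{Hir}), and
Proposition~\ref{Prop:SchmidSeed} below is a computation of the same kind.

Section~\ref{Sec:Background} contains the structure theory which we need, and
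Section~\ref{Sec:FJ} the facts on Fourier-Jacobi coefficients. In
Section~\ref{Sec:Reduction} we carry out the reduction to the fibers. The two
theorems are proved in Sections~\ref{Sec:Proof} and~\ref{Sec:Cohomology}.

\section{Background on bounded symmetric domains}\label{Sec:Background}

In this section we fix the notation and describe the fibration by balls on the
level of Lie algebras. General references are~\cite{Pya} and Chapter~III
of~\cite{AMRT}.

\subsection{The grading of $\lie{g}$}

Let $G$ be a connected simple linear Lie group of real rank at least two such
that $D=G/K$ is a bounded symmetric domain. Let $\lie{g}=\lie{k}\oplus\lie{p}$ be
the Cartan decomposition. There is an element $\zeta$ in the center of
$\lie{k}^\C$ such that
\begin{equation*}
\lie{g}^\C=\lie{p}^-\oplus\lie{k}^\C\oplus\lie{p}^+
\end{equation*}
is the decomposition into the eigenspaces of $\ad(\zeta)$ for the eigenvalues
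$-1$, $0$, $1$. The algebra $U(\lie{g}^\C)$ acts on $C^\infty(G)$ by left
invariant differential operators, where
$(\xi f)(g)=\frac{d}{dx}\big|_{0}f\bigl(g\exp(x\xi)\bigr)$ for $\xi\in\lie{g}$.

The highest root determines elements $H,X,Y\in\lie{g}$ with $[H,X]=2X$,
$[H,Y]=-2Y$ and $[X,Y]=H$ such that
\begin{equation*}
h:=-i(X-Y)\in\lie{k}^\C\quad\text{and}\quad
e^\pm:=\tfrac{1}{2}\bigl(H\pm i(X+Y)\bigr)\in\lie{p}^\pm.
\end{equation*}
We have $[h,e^\pm]=\pm2e^\pm$ and $[e^+,e^-]=h$, as well as
\begin{equation}\label{Eqn:Triple}
H=e^++e^-,\qquad e^\pm=\tfrac{1}{2}H\pm iX\pm\tfrac{1}{2}h.
\end{equation}
The eigenspaces of $\ad(H)$ form a grading
\begin{equation*}
\lie{g}=\lie{g}_{-2}\oplus\lie{g}_{-1}\oplus\lie{g}_0\oplus\lie{g}_1\oplus
\lie{g}_2,\qquad\lie{g}_2=\R X,\qquad\lie{g}_0=\lie{m}\oplus\R H,
\end{equation*}
where $\lie{m}$ is the centralizer of $H,X,Y$. We write $\dim\lie{g}_1=2(d-1)$.
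Let $\beta$ be the multiple of the Killing form with $\beta(e^+,e^-)=1$. The
Killing form and the Cartan involution define a $K$--invariant norm on $\lie{g}$
for which the grading is orthogonal. We scale it so that $\abs{X}=1$.

Let $P$ be the stabilizer of the line $\R X$ in $G$ and let $J$ be the stabilizer
of $X$. The group $P$ is parabolic with Lie algebra
$\lie{g}_0\oplus\lie{g}_1\oplus\lie{g}_2$, and we have $G=P^0K=KP^0$. The Lie
algebra of $J$ is $\lie{j}=\lie{m}\oplus\lie{g}_1\oplus\lie{g}_2$. For $t>0$ we
set $a_t:=\exp\bigl(\frac{1}{2}\log(t)H\bigr)$, so that $\Ad(a_t)$ acts on
$\lie{g}_r$ by $t^{r/2}$. We define the height of $g\in G$ by
\begin{equation*}
y(g):=\abs{\Ad(g^{-1})X}^{-1}.
\end{equation*}

\begin{lemma}\label{Lem:Height}
Every element of $P$ is of the form $ja_t$ with $j\in J$ and $t>0$. For
$\kappa\in K$ we have $y(ja_t\kappa)=t$.
\end{lemma}

\begin{proof}
The second claim is clear. For the first one we must show that $X$ is not
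conjugate to a negative multiple of itself. The $\lie{k}$--component of $X$ is
$\frac{i}{2}h$ and $\beta(h,\zeta)=\beta\bigl(e^+,[e^-,\zeta]\bigr)=1$, so
$\beta(X,\zeta)\not=0$. Since $G=KP^0$ and since $K$ fixes $\zeta$, the number
$\beta\bigl(\Ad(g)X,\zeta\bigr)$ is a positive multiple of $\beta(X,\zeta)$ for
every $g\in G$.
\end{proof}

\subsection{The fibration by balls}

The ideal $\lie{b}:=\R H\oplus\lie{g}_1\oplus\lie{g}_2$ of $\Lie(P)$ is the
normal $j$--algebra of the unit ball $\mbb{B}_d$. The orbits of the corresponding
group in $D$ are the fibers of the equivariant holomorphic submersion
$\pi\colon D\to D'$ used in~\cite{Mie}, and $D'$ is the symmetric domain of
$\lie{m}$. If a fiber is realized as the Siegel domain
$\bigl\{\im(z)>\norm{w}^2\bigr\}$, then $y$ is a multiple of $\im(z)-\norm{w}^2$.
We use the compatibility of this fibration with the complex structure in the
following infinitesimal form.

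The element $\zeta':=\zeta-\frac{1}{2}h$ commutes with $e^\pm$ and therefore lies
in $\lie{m}^\C\cap\lie{k}^\C$. The operator $\ad(\zeta')$ is diagonalizable with
real eigenvalues. We call its eigenvectors \emph{homogeneous} and their
eigenvalues \emph{degrees}. Let $\lie{j}^+$ and $\lie{j}^-$ be spanned by the
elements of $\lie{j}^\C$ of positive and of negative degree, respectively.

\begin{lemma}\label{Lem:Structure}
The following holds.
\begin{enumerate}
\item We have $\lie{g}^\C=\lie{j}^+\oplus\C X\oplus\C H\oplus\lie{j}^-\oplus
\lie{k}^\C$, and all summands are invariant under $\ad(\zeta')$.
\item We have $\lie{j}^\pm\subset\lie{p}^\pm\oplus[\lie{k}^\C,\lie{k}^\C]$.
\item The eigenvalues of $\ad(h)$ on $\lie{p}^+$ are $2$, with eigenspace
$\C e^+$, then $1$, with multiplicity $d-1$, and $0$, with eigenspace
$\lie{m}^\C\cap\lie{p}^+$.
\item If $\xi\in\lie{p}^+$ and $[h,\xi]=\xi$, then
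$\xi+[e^-,\xi]\in\lie{g}_1^\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\lie{m}^\C$ we have $\ad(\zeta')=\ad(\zeta)$. A non-zero element
$w\in\lie{g}_1^\C$ of degree $c$ generates a two-dimensional module under
$H,X,Y$, on which $\ad(\zeta)$ has the eigenvalues $c\pm\frac{1}{2}$. Both lie in
$\{-1,0,1\}$. Hence $c=\pm\frac{1}{2}$ and $w\in\lie{p}^\pm\oplus\lie{k}^\C$. The
component of $w$ in $\lie{k}^\C$ has non-zero degree and is thus a commutator.
This proves~(2). It also shows that $\lie{j}^+\oplus\lie{j}^-$ is the
complexification of $(\lie{m}\cap\lie{p})\oplus\lie{g}_1$, so that (1) follows
from $\lie{g}=(\lie{m}\cap\lie{p})\oplus\lie{b}\oplus\lie{k}$.

Since $[e^+,\lie{p}^+]=0$, the eigenvectors of $\ad(h)$ in $\lie{p}^+$ are
highest weight vectors for $h,e^+,e^-$. Those of weight $2$ are multiples of
$e^+$, those of weight $0$ lie in $\lie{m}^\C$, and those of weight $1$
correspond to the elements of degree $\frac{1}{2}$ in $\lie{g}_1^\C$. Complex
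conjugation changes the sign of the degree, so the latter form a space of
dimension $d-1$. This proves~(3).

For $\xi$ as in~(4) we have $[e^+,\xi]=0$, $\bigl[e^+,[e^-,\xi]\bigr]=\xi$ and
$\bigl[e^-,[e^-,\xi]\bigr]=0$. By~\eqref{Eqn:Triple} the operator $\ad(H)$
interchanges $\xi$ and $[e^-,\xi]$ and hence fixes their sum.
\end{proof}

\subsection{Lattices containing a transvection}

\begin{definition}\label{Def:Transvection}
A transvection is an element of $G$ which is conjugate to $\exp(xX)$ for some
real $x\not=0$.
\end{definition}

\begin{example}
An arithmetic lattice contains a transvection as soon as a conjugate of $P$ is
defined over $\Q$. This is the case if the $\Q$--rank equals the real rank. Such
a $\Q$--form exists for every $G$ (see~\cite{Mor}), and $\Sp(2n,\Z)$ is an
example. A non-uniform lattice in ${\rm{SO}}(2,n)^0$ with $n$ odd comes from a
rational quadratic form. For $n\geq5$ this form has Witt index two by Meyer's
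theorem, so the two ranks agree here as well.
\end{example}

From now on $\Gamma$ is a lattice which contains a transvection. After a
conjugation we have $\Gamma\cap\exp(\R X)=\exp(\Z\omega X)$ for some $\omega>0$.
We set $\Gamma_J:=\Gamma\cap J$.

\begin{lemma}\label{Lem:Orbit}
The orbit $\Ad(\Gamma)X$ is an infinite subset of a lattice $\Lambda$ in the
vector space $\lie{g}$. It meets $\R X$ only in $X$.
\end{lemma}

\begin{proof}
As $\Gamma$ contains a non-trivial unipotent element, it is not uniform. By the
arithmeticity theorem (\cite{Mar}) the group $\Ad(\Gamma)$ is an arithmetic
subgroup of a $\Q$--form of the adjoint group, so it preserves a lattice
$\Lambda\subset\lie{g}$. The operator $\ad(\omega X)$ is the logarithm of a
unipotent element of $\Ad(\Gamma)$ and is therefore rational with respect to
$\Lambda$. So is the image $\R X$ of its square. After scaling $\Lambda$ we have
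$X\in\Lambda$. The orbit is infinite by Borel's density theorem. If
$\Ad(\gamma)X=cX$, then $c>0$ by Lemma~\ref{Lem:Height}. Since multiplication by
$c$ is an automorphism of $\Lambda\cap\R X$, we get $c=1$.
\end{proof}

\section{Fourier-Jacobi coefficients}\label{Sec:FJ}

We now expand a holomorphic cusp form with respect to the one parameter group
$\exp(\R X)$, which acts along the fibers of $\pi$.

A function $f$ on $G$ has type $\chi$, where $\chi$ is a character of $K$, if
$f(g\kappa)=\chi(\kappa)f(g)$ holds for all $\kappa\in K$. Such functions are the
sections of a homogeneous line bundle on $D$, and the holomorphic sections are
those with $\lie{p}^-f=0$. The integer $k:=d\chi(h)$ is called the weight.

For suitable high powers of the canonical bundle there exist non-zero holomorphic
cusp forms for $\Gamma$, and cusp forms are bounded on $G$ (see~\cite{BB}). We
may therefore fix a character $\chi$ of weight $k>0$ and a function $F\not=0$ of
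type $\chi$ which is holomorphic, bounded and left invariant under $\Gamma$. For
$\nu\in\frac{2\pi}{\omega}\Z$ we set
\begin{equation*}
F_\nu(g):=\frac{1}{\omega}\int_0^\omega F\bigl(\exp(xX)g\bigr)e^{-i\nu x}\,dx.
\end{equation*}
The function $F_\nu$ is again bounded, holomorphic and of type $\chi$. It is left
invariant under $\Gamma_J$, because $J$ centralizes $\exp(\R X)$. It has
\emph{index} $\nu$, by which we mean that
$F_\nu\bigl(\exp(xX)g\bigr)=e^{i\nu x}F_\nu(g)$. By
Lemma~\ref{Lem:Structure}~(2) we have
\begin{equation}\label{Eqn:Lowest}
\lie{j}^-F_\nu=0.
\end{equation}

We write $\vartheta:=t\frac{d}{dt}$.

\begin{lemma}\label{Lem:Disc}
Let $f\in C^\infty(G)$ have index $\nu$ and satisfy $hf=qf$ with $q\in\C$. Then
for all $j\in J$ and $t>0$ we have $(Hf)(ja_t)=2\vartheta f(ja_t)$,
$(Xf)(ja_t)=i\nu tf(ja_t)$ and
\begin{equation*}
(e^\pm f)(ja_t)=\bigl(\vartheta\mp\nu t\pm\tfrac{q}{2}\bigr)f(ja_t).
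\end{equation*}
\end{lemma}

\begin{proof}
Use $ja_t\exp(xH)=ja_{te^{2x}}$ and $ja_t\exp(xX)=\exp(txX)ja_t$ together
with~\eqref{Eqn:Triple}.
\end{proof}

In particular, the equation $e^-F_\nu=0$ yields
\begin{equation}\label{Eqn:Profile}
F_\nu(ja_t\kappa)=F_\nu(j)\,t^{k/2}e^{-\nu(t-1)}\chi(\kappa).
\end{equation}

\begin{proposition}\label{Prop:ManyIndices}
The set $I:=\{\nu;\ F_\nu\not=0\}$ is infinite and consists of positive numbers.
For every $\nu\in I$ there is a $j\in J$ with $F_\nu(j)\not=0$.
\end{proposition}

\begin{proof}
The last claim follows from~\eqref{Eqn:Profile}. Since $F_\nu$ is bounded and
$k>0$, the same formula shows for $t\to\infty$ that every $\nu\in I$ is positive.
If $I$ were finite, then $F=\sum_{\nu\in I}F_\nu$ would satisfy
$\abs{F}\leq Cy^{k/2}$ on $G$. By Lemma~\ref{Lem:Orbit} the orbit $\Ad(\Gamma)X$
is unbounded, so $\inf_{\gamma\in\Gamma}y(\gamma g)=0$ for every $g\in G$. As $F$
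is $\Gamma$--invariant, this would imply $F=0$.
\end{proof}

\section{Reduction to the fibers}\label{Sec:Reduction}

In this section we change $F_\nu$ by a function of the height and obtain joint
eigenfunctions of exponential growth which are invariant under $\Gamma_J$.

\subsection{Radial parts}

For $u\in C^\infty(\R^{>0})$ we consider the function $F_\nu\,u(y)$ on $G$. It
has type $\chi$ and index $\nu$. The left invariant vector fields given by
$\Lie(P)^\C$ are tangent to $P$ and thus act on functions on $P$. The restriction
of $y$ to $P$ is a character which is trivial on $J$. Together
with~\eqref{Eqn:Lowest} this gives
\begin{equation}\label{Eqn:LowestOnP}
\xi\bigl(F_\nu\,u(y)\bigr)=0\quad\text{on $P$ for all $\xi\in\lie{j}^-$.}
\end{equation}

\begin{proposition}\label{Prop:Radial}
For every $L\in U(\lie{g}^\C)^K$ there are constants $c_{pq}$, almost all zero
and depending only on $L$ and $\chi$, such that
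\begin{equation*}
L\bigl(F_\nu\,u(y)\bigr)=F_\nu\,(L_\nu u)(y),\quad\text{where}\quad
L_\nu:=\sum_{p,q\geq0}c_{pq}(i\nu t)^p(2\vartheta+k-2\nu t)^q,
\end{equation*}
holds for all $\nu$ and all $u$.
\end{proposition}

\begin{proof}
Put $f:=F_\nu\,u(y)$. Both sides have type $\chi$, so it suffices to compare them
on $P$. We choose a homogeneous basis of $\lie{g}^\C$ adapted to
Lemma~\ref{Lem:Structure}~(1). By the Poincar\'e-Birkhoff-Witt theorem $L$ is a
linear combination of monomials
\begin{equation*}
M^+X^pH^qM^-M_K,
\end{equation*}
where $M^\pm$ is a product of basis elements of $\lie{j}^\pm$ and $M_K$ is a
product of basis elements of $\lie{k}^\C$. Since $L$ commutes with
$\zeta'\in\lie{k}^\C$, only monomials of total degree zero occur.

The factor $M_K$ multiplies $f$ by a constant which depends only on $M_K$ and
$\chi$. This constant vanishes unless $M_K$ has degree zero, because $d\chi$
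vanishes on commutators. The other factors are tangent to $P$. If $M^-\not=1$,
the monomial contributes zero on $P$ by~\eqref{Eqn:LowestOnP}. If $M^-=1$ and
$M_K$ has degree zero, then $M^+$ has degree zero, i.\,e.\ $M^+=1$. Consequently
$Lf=\sum c_{pq}X^pH^qf$ on $P$.

By Lemma~\ref{Lem:Disc} and~\eqref{Eqn:Profile} the operators $X$ and $H$
preserve the space of functions on $P$ of the form $F_\nu\,u(y)$. They act on $u$
by $i\nu t$ and by $2\vartheta+k-2\nu t$, respectively.
\end{proof}

Let $(E_r^+)$ be a basis of $\lie{p}^+$, let $(E_r^-)$ be the dual basis of
$\lie{p}^-$ with respect to $\beta$, and set $\square:=\sum_rE_r^+E_r^-$. The
Casimir element is the sum of $2\,\square$ and a central element of
$U(\lie{k}^\C)$. Hence $\square$ lies in the center of $U(\lie{g}^\C)^K$. On
functions of type $\chi$, viewed as sections of a line bundle on $D$, it is an
elliptic operator.

\begin{lemma}\label{Lem:Laplacian}
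We have $\square\bigl(F_\nu\,u(y)\bigr)=F_\nu\,(\square_\nu u)(y)$ with
$\square_\nu=(\vartheta+k-d-2\nu t)\vartheta$.
\end{lemma}

\begin{proof}
We compute on $P$ with $f:=F_\nu\,u(y)$. We choose the $E_r^+$ to be eigenvectors
of $\ad(h)$, with $E_1^\pm=e^\pm$, and apply Lemma~\ref{Lem:Structure}~(3). If
$[h,E_r^+]=0$, then $E_r^\pm\in\lie{j}^\pm$ and $E_r^+E_r^-f$ vanishes on $P$.

Suppose that $[h,E_r^+]=E_r^+$. Then $E_r^-$ has degree $-\frac{1}{2}$ and thus
lies in $\lie{j}^-\oplus[\lie{k}^\C,\lie{k}^\C]$ by
Lemma~\ref{Lem:Structure}~(1). Hence $E_r^-f$ vanishes on $P$. Put
$\eta:=-[e^-,E_r^+]\in\lie{k}^\C$. This element has degree $\frac{1}{2}$, so
$\eta f=0$ on $G$. By Lemma~\ref{Lem:Structure}~(4) the vector field $E_r^+-\eta$
is tangent to $P$. On $P$ we obtain
\begin{equation*}
E_r^+E_r^-f=\eta E_r^-f=[\eta,E_r^-]f.
\end{equation*}
The element $[\eta,E_r^-]\in\lie{p}^-$ has eigenvalue $-2$ for $\ad(h)$ and is
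therefore a multiple of $e^-$. Because of $[\eta,e^+]=E_r^+$ we have
$\beta\bigl([\eta,E_r^-],e^+\bigr)=-\beta(E_r^-,E_r^+)=-1$, so it equals $-e^-$.

Summing up, we get $\square f=(e^++1-d)e^-f$ on $P$. We apply
Lemma~\ref{Lem:Disc} to $f$ with $q=k$ and to $e^-f$ with $q=k-2$. In view
of~\eqref{Eqn:Profile} the operator $e^-$ acts on $u$ by $\vartheta$, and $e^+$
acts on the result by $\vartheta-2\nu t+k-1$.
\end{proof}

Note that the operator $\square_\nu$ depends on $D$ only through the dimension
$d$ of the fibers.

\subsection{Eigenfunctions of exponential growth}

Let $s>0$ be a real number such that $b:=2s+k-d+1$ is positive. We define
\begin{equation*}
u_\nu(t):=t^s\,{}_1F_1(s;b;2\nu t)\quad\text{and}\quad
\varphi_\nu:=F_\nu\,u_\nu(y),
\end{equation*}
where ${}_1F_1(s;b;x)=\sum_{r\geq0}\frac{s(s+1)\dotsm(s+r-1)}
{b(b+1)\dotsm(b+r-1)}\frac{x^r}{r!}$ is Kummer's function.

\begin{proposition}\label{Prop:Seed}
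There is a character $\lambda$ of $U(\lie{g}^\C)^K$, depending only on $\chi$ and
$s$, such that the following holds for every $\nu\in I$.
\begin{enumerate}
\item We have $L\varphi_\nu=\lambda(L)\varphi_\nu$ for all
$L\in U(\lie{g}^\C)^K$.
\item There is a $C>0$ such that $\abs{\varphi_\nu}\leq Cy^{s+k/2}e^{Cy}$ on $G$.
\item There is a $c_\nu>0$ such that for every $j\in J$ we have
\begin{equation*}
\varphi_\nu(ja_t)=\bigl(c_\nu+o(1)\bigr)F_\nu(j)\,t^{d-1-k/2}e^{\nu t}
\qquad(t\to\infty).
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
A series $u=t^s\sum_{r\geq0}\alpha_r(2\nu t)^r$ solves
$\square_\nu u=s(s+k-d)u$ if and only if
\begin{equation*}
r(b+r-1)\alpha_r=(s+r-1)\alpha_{r-1}\qquad(r\geq1),
\end{equation*}
i.\,e.\ if and only if $u=\alpha_0u_\nu$. Let $L\in U(\lie{g}^\C)^K$. By
Proposition~\ref{Prop:Radial} the function $L_\nu u_\nu$ is a series of this
shape, with leading coefficient
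\begin{equation*}
\lambda(L):=\sum_qc_{0q}(2s+k)^q.
\end{equation*}
Since $L$ commutes with $\square$ and $F_\nu$ does not vanish identically on $J$,
the function $L_\nu u_\nu$ solves the same equation as $u_\nu$. Hence
$L_\nu u_\nu=\lambda(L)u_\nu$. This proves~(1), and it follows that $\lambda$ is
multiplicative.

The other two claims follow from~\eqref{Eqn:Profile}, the boundedness of $F_\nu$
and the classical fact that $x^{b-s}e^{-x}\,{}_1F_1(s;b;x)$ has a finite positive
limit for $x\to\infty$ if $s,b>0$.
\end{proof}

\section{Proof of the main theorem}\label{Sec:Proof}

\subsection{Poincar\'e series}

We next pass from $\Gamma_J$ to $\Gamma$. The following estimate shows that
exponential growth survives this step.

\begin{proposition}\label{Prop:Poincare}
Let $\sigma>0$ be such that $\sum_{\xi\in\Ad(\Gamma)X}\abs{\xi}^{-\sigma}$
converges. Let $\varphi$ be a continuous function on $\Gamma_J\backslash G$ with
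$\abs{\varphi}\leq Cy^\sigma e^{Cy}$. Then the series
\begin{equation*}
(\mathcal{P}\varphi)(g):=\sum_{\gamma\in\Gamma_J\backslash\Gamma}
\varphi(\gamma g)
\end{equation*}
converges absolutely and locally uniformly to a function on $\Gamma\backslash G$.
For every $j\in J$ there is a $C'>0$ such that
\begin{equation*}
(\mathcal{P}\varphi)(ja_t)=\varphi(ja_t)+O\bigl(e^{C'\sqrt{t}}\bigr)\qquad
(t\to\infty).
\end{equation*}
\end{proposition}

By Lemma~\ref{Lem:Orbit} every $\sigma>\dim G$ satisfies the hypothesis.

\begin{proof}
The map $\gamma\mapsto\xi=\Ad(\gamma^{-1})X$ is a bijection from
$\Gamma_J\backslash\Gamma$ onto $\Ad(\Gamma)X$, and
$y(\gamma g)=\abs{\Ad(g^{-1})\xi}^{-1}$. For $g$ in a compact set we thus have
$y(\gamma g)\leq C_1\abs{\xi}^{-1}$. These numbers are bounded, since $\xi$ is a
non-zero element of $\Lambda$. Hence
$\abs{\varphi(\gamma g)}\leq C_2\abs{\xi}^{-\sigma}$, which proves convergence.

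Now we fix $j\in J$. The lattice $\Ad(j^{-1})\Lambda$ contains $X$, so its image
in $\lie{g}/\R X$ is discrete. If $\gamma\notin\Gamma_J$, then $\xi\notin\R X$ by
Lemma~\ref{Lem:Orbit}. Therefore the distance from $\Ad(j^{-1})\xi$ to
$\lie{g}_2=\R X$ is bounded below by a positive constant. For $t\geq1$ the
eigenvalue of $\Ad(a_t^{-1})$ on $\lie{g}_2$ is $t^{-1}$, and its eigenvalues on
the other summands of the orthogonal grading are at least $t^{-1/2}$. We conclude
that
\begin{equation*}
y(\gamma ja_t)\leq C_3\sqrt{t}\quad\text{and}\quad
y(\gamma ja_t)\leq C_3\,t\,\abs{\xi}^{-1}
\end{equation*}
for all $\gamma\notin\Gamma_J$ and $t\geq1$. We use the first bound in the
exponential factor and the second one in the power. The sum over the non-trivial
cosets is then at most $C_4t^\sigma e^{CC_3\sqrt{t}}$.
\end{proof}

\subsection{The counterexamples}

We can now prove the first theorem of the introduction in a more precise form.

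\begin{theorem}\label{Thm:Main}
Let $G$ be a connected simple linear Lie group of Hermitian type and of real rank
at least two, and let $\Gamma\subset G$ be a lattice containing a transvection.
Let $F\not=0$ be a holomorphic cusp form for $\Gamma$ of type $\chi$ and weight
$k>0$, and let $s>0$ satisfy $s+\frac{k}{2}>\dim G$. Then the infinitely many
functions $f_\nu:=\mathcal{P}\varphi_\nu$, $\nu\in I$, are smooth functions of
type $\chi$ on $\Gamma\backslash G$ with $Lf_\nu=\lambda(L)f_\nu$ for all
$L\in U(\lie{g}^\C)^K$. No non-trivial linear combination of them has moderate
growth. In particular, they are linearly independent.
\end{theorem}

\begin{proof}
The assumption on $s$ implies $b>0$. By Proposition~\ref{Prop:Seed}~(2) we may
apply Proposition~\ref{Prop:Poincare} with $\sigma=s+\frac{k}{2}$. Thus $f_\nu$
is a continuous function of type $\chi$ on $\Gamma\backslash G$. Since the
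operators $L$ commute with left translations, $Lf_\nu=\lambda(L)f_\nu$ holds in
the sense of distributions. The equation for $L=\square$ is elliptic, so $f_\nu$
is smooth. The set $I$ is infinite by Proposition~\ref{Prop:ManyIndices}.

Let $f=\sum_\mu z_\mu f_\mu$ be a non-trivial finite linear combination and let
$\nu$ be the largest index with $z_\nu\not=0$. We choose $j\in J$ with
$F_\nu(j)\not=0$. Propositions~\ref{Prop:Seed}~(3) and~\ref{Prop:Poincare} give
\begin{equation*}
f(ja_t)=\bigl(z_\nu c_\nu F_\nu(j)+o(1)\bigr)t^{d-1-k/2}e^{\nu t}\qquad
(t\to\infty).
\end{equation*}
Since $\nu>0$ and since $\norm{ja_t}$ is bounded by a power of $t$, the function
$f$ does not have moderate growth.
\end{proof}

\begin{example}
Let $\Gamma=\Sp(2n,\Z)$ with $n\geq2$. We write the points of the Siegel upper
half space as
$Z=\left(\begin{smallmatrix}\tau&z\\{}^tz&\tau'\end{smallmatrix}\right)$ with
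$\tau'\in\C$. Then $\pi(Z)=\tau$, $d=n$ and $y=\det\im(Z)/\det\im(\tau)$. Under
the isomorphism $\lie{g}\cong{\rm{Sym}}^2\R^{2n}$ the orbit of $X$ consists of
the squares of the primitive vectors in $\Z^{2n}$, so that
Proposition~\ref{Prop:Poincare} applies to every $\sigma>n$. Let
$\phi(\tau,z)e^{2\pi im\tau'}$ be a non-zero term in the Fourier-Jacobi expansion
of a cusp form of weight $k$. In classical notation our function is
\begin{equation*}
\sum_{\gamma\in\Gamma_J\backslash\Gamma}\Bigl(\phi(\tau,z)\,e^{2\pi im\tau'}\,
y^s\,{}_1F_1(s;2s+k-n+1;4\pi my)\Bigr)\Big|_k\gamma,
\end{equation*}
where $s>0$ and $s+\frac{k}{2}>n$. For $n=2$ one may take the first coefficient
of Igusa's cusp form of weight $10$ and any $s>0$.
\end{example}

\begin{remark}
For $s=0$ Kummer's function is constant, and the series is a holomorphic
Poincar\'e series of moderate growth. This agrees with Koecher's principle.
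\end{remark}

\section{Application to automorphic cohomology}\label{Sec:Cohomology}

In this section $G=\Sp(4,\R)$ and $K={\rm{U}}(2)$, and the fibration is the one
of the last example. We apply the same construction to the first order system
which describes the cohomology of a period domain.

\subsection{The period domain and Schmid's equations}

Let $T\subset K$ be the maximal torus whose complexified Lie algebra is spanned
by $2\zeta'$ and $h$. We denote a weight of $T$ by the pair of its values on
these two elements. The weights of $\lie{p}^+$ are $(2,0)$, $(1,1)$ and $(0,2)$,
the last one being that of $e^+$, and the compact roots are $\pm(1,-1)$. We equip
$\Omega:=G/T$ with the invariant complex structure whose holomorphic tangent
space at the base point corresponds to the positive system
\begin{equation*}
(1,1),\quad(0,-2),\quad(1,-1),\quad(2,0).
\end{equation*}
Both simple roots $(1,1)$ and $(0,-2)$ are non-compact, and $\Omega$ is the
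period domain of weight three with Hodge numbers $(1,1,1,1)$. It contains the
compact curve $K/T\cong\mbb{P}_1(\C)$.

Let $k>l>0$ be integers and let $W$ be the irreducible $K$--module of highest
weight $\mu=(k,-l)$. Let $\mathcal{L}_{k,l}$ be the homogeneous holomorphic line
bundle on $\Omega$ with $H^1(K/T,\mathcal{L}_{k,l})\cong W^*$. The sufficiently
negative line bundles are those for which $l$ and $k-l$ are large. The element
$-1\in G$ acts trivially on $\mathcal{L}_{k,l}$ if and only if $k\equiv l\pmod2$.

The $K$--module $\lie{p}^\C\otimes W$ is the sum of six irreducible submodules
with highest weights $\mu\pm\alpha$, where $\alpha$ runs through the positive
non-compact roots. We let $K$ act on $C^\infty(G)$ by right translations. A
$K$--equivariant linear map $\Phi\colon W\to C^\infty(G)$ induces the
$K$--equivariant map
\begin{equation*}
\Phi'\colon\lie{p}^\C\otimes W\to C^\infty(G),\quad\xi\otimes w\mapsto
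\xi\,\Phi(w).
\end{equation*}

\begin{definition}
We say that $\Phi$ solves Schmid's equations if $\Phi'$ vanishes on the three
submodules with highest weights $\mu-\alpha$, i.\,e.\ with highest weights
$(k-2,-l)$, $(k-1,-l-1)$ and $(k,-l+2)$.
\end{definition}

We use the following case of a theorem of Schmid.

\begin{theorem}[\cite{Sch}, see also~\cite{HP}]\label{Thm:Schmid}
If $l$ and $k-l$ are sufficiently large, then Schmid's equations form an elliptic
system on $G/K$, the groups $H^q(\Omega,\mathcal{L}_{k,l})$ vanish for
$q\not=1$, and $H^1(\Omega,\mathcal{L}_{k,l})$ is $G$--equivariantly isomorphic
to the space of all solutions $\Phi$, on which $G$ acts by left translations.
\end{theorem}

\subsection{Solutions of exponential growth}

Let $\Gamma=\Sp(4,\Z)$ and let $k\equiv l\pmod2$. For every sufficiently large
$k$ there is a Siegel cusp form $F\not=0$ of weight $k$ (\cite{Igu}). Its type
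$\chi$ has the weight $(k,k)$ on $T$. We keep the notation $F_\nu$ and $I$ of
Section~\ref{Sec:FJ}.

Let $E\in\lie{k}^\C$ be a root vector for $(1,-1)$. We choose a basis
$w_0,\dotsc,w_{k+l}$ of $W$ such that $w_r$ has weight $(k-r,-l+r)$ and
$Ew_r=w_{r-1}$ for $r\geq1$. Let $\ell\in W^*$ be the coefficient of $w_0$. The
group $K\cap P={\rm{U}}(1)\times\{\pm1\}$ lies in $J\cap T$ and commutes with the
$a_t$. Since $k\equiv l\pmod2$, we have $\ell(\kappa w)=\chi(\kappa)\ell(w)$ for
$\kappa\in K\cap P$. Therefore the formula
\begin{equation}\label{Eqn:SchmidSeed}
\Phi_\nu(w)(ja_t\kappa):=F_\nu(j)\,t^{1+l/2}e^{\nu t}\,\ell(\kappa w)\qquad
(j\in J,\ t>0,\ \kappa\in K)
\end{equation}
gives a well-defined $K$--equivariant map
$\Phi_\nu\colon W\to C^\infty(\Gamma_J\backslash G)$.

\begin{proposition}\label{Prop:SchmidSeed}
The map $\Phi_\nu$ solves Schmid's equations.
\end{proposition}

\begin{proof}
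Since $G=PK$, the map $\Phi_\nu'$ vanishes on a $K$--submodule as soon as the
images of its weight vectors vanish on $P$. Put $\psi_r:=\Phi_\nu(w_r)$. For
$r>0$ the function $\psi_r$ vanishes on $P$. By~\eqref{Eqn:Profile} the
restriction of $\psi_0$ to $P$ is of the form $F_\nu\,u(y)$, so it is annihilated
by $\lie{j}^-$ according to~\eqref{Eqn:LowestOnP}.

We claim that $\xi\psi_r$ vanishes on $P$ whenever $\xi\in\lie{p}^\C$ is a root
vector and the first entry of the weight of $\xi\otimes w_r$ is less than $k$.
Using Lemma~\ref{Lem:Structure}~(1) we write $\xi=\xi_P+\xi_K$ with
$\xi_P\in\lie{j}^+\oplus\C X\oplus\C H\oplus\lie{j}^-$ and $\xi_K\in\lie{k}^\C$,
both of the same degree as $\xi$. The vector $\xi_Kw_r$ has no component along
$w_0$, so $\xi_K\psi_r=\Phi_\nu(\xi_Kw_r)$ vanishes on $P$. If $r>0$, then
$\xi_P\psi_r$ vanishes on $P$ because $\xi_P$ is tangent to $P$. If $r=0$, then
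$\xi$ has negative degree, hence $\xi_P\in\lie{j}^-$, and again $\xi_P\psi_0$
vanishes on $P$. This proves the claim.

The claim covers all weight vectors in the submodules with highest weights
$(k-2,-l)$ and $(k-1,-l-1)$. In the submodule with highest weight $(k,-l+2)$ it
covers all of them except for the highest weight vector. With $e_1:=[E,e^+]$ and
$e_2:=[E,e_1]$ this vector is
\begin{equation*}
v:=e^+\otimes w_0-e_1\otimes w_1+e_2\otimes w_2,
\end{equation*}
since $v$ has the right weight and $Ev=0$.

We evaluate the three terms of $\Phi_\nu'(v)$ on $P$. The element $e_2$ has
weight $(2,0)$ and lies in $\lie{m}^\C$, so $e_2\psi_2=0$ on $P$. From
$[e^-,E]=0$ we get $[e^-,e_1]=-[E,h]=-E$. By Lemma~\ref{Lem:Structure}~(4) the
vector field $e_1-E$ is tangent to $P$, so $e_1\psi_1=E\psi_1=\psi_0$ on $P$.
Finally, $\psi_0$ has index $\nu$ and satisfies $h\psi_0=-l\psi_0$.
Lemma~\ref{Lem:Disc} now yields
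\begin{equation*}
\Phi_\nu'(v)(ja_t)=F_\nu(j)\Bigl(\vartheta-\nu t-\frac{l}{2}-1\Bigr)
\bigl(t^{1+l/2}e^{\nu t}\bigr)=0.\qedhere
\end{equation*}
\end{proof}

\subsection{Proof of the second theorem}

\begin{theorem}
Let $\Gamma$ be a subgroup of finite index in $\Sp(4,\Z)$. If $l$ and $k-l$ are
sufficiently large and $k\equiv l\pmod2$, then
$H^1(\Omega,\mathcal{L}_{k,l})^\Gamma$ is infinite-dimensional. If $\Gamma$ is
torsion-free, then so is $H^1(\Gamma\backslash\Omega,\mathcal{L}_{k,l})$.
\end{theorem}

\begin{proof}
For the first claim we may assume that $\Gamma=\Sp(4,\Z)$ and that
$\sigma:=1+\frac{l}{2}>\dim G$. Since $F_\nu$ is bounded, \eqref{Eqn:SchmidSeed}
shows that each function $\Phi_\nu(w)$ satisfies the hypothesis of
Proposition~\ref{Prop:Poincare}. Hence
$\Psi_\nu(w):=\mathcal{P}\bigl(\Phi_\nu(w)\bigr)$ defines a $K$--equivariant map
from $W$ to the continuous functions on $\Gamma\backslash G$. By
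Proposition~\ref{Prop:SchmidSeed} it solves Schmid's equations in the sense of
distributions, and by ellipticity it is smooth. Theorem~\ref{Thm:Schmid} turns it
into a class in $H^1(\Omega,\mathcal{L}_{k,l})^\Gamma$.

For every $j\in J$ we have
\begin{equation*}
\Psi_\nu(w_0)(ja_t)=F_\nu(j)\,t^{1+l/2}e^{\nu t}+O\bigl(e^{C'\sqrt{t}}\bigr)
\qquad(t\to\infty).
\end{equation*}
Considering the largest index in a linear relation, as in the proof of
Theorem~\ref{Thm:Main}, we see that the $\Psi_\nu$ with $\nu\in I$ are linearly
independent. By Proposition~\ref{Prop:ManyIndices} there are infinitely many of
them.

If $\Gamma$ is torsion-free, it acts freely and properly on $\Omega$. Since
$H^0(\Omega,\mathcal{L}_{k,l})=0$, the spectral sequence of the covering
$\Omega\to\Gamma\backslash\Omega$ gives
$H^1(\Gamma\backslash\Omega,\mathcal{L}_{k,l})\cong
H^1(\Omega,\mathcal{L}_{k,l})^\Gamma$, and the second claim follows.
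\end{proof}

\end{document}
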